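\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\logit}{\operatorname{logit}}
\newcommand{\tr}{\operatorname{Tr}}
\numberwithin{equation}{section}

\begin{document}
\title{Importance sampling for exponential random graphs at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The normalizing constant of an exponential random graph model is a standard example of an intractable quantity. Local Markov chains can take exponential time to mix, and importance sampling from another parameter value typically needs $\exp(cn^2)$ draws on $n$ vertices. We show that every dense exponential random graph model, with parameters of any sign and size and with vertex covariates, has an importance sampling scheme with branching whose required sample size is $O(n^2)$. The scheme is constructed deterministically in time $\exp((\log n)^C)$, and each draw then takes polynomial time. Thus the normalizing constant can be computed to any relative accuracy, and the model can be sampled, in quasi-polynomial time. No assumption is made about phase transitions or symmetry breaking. The proof also shows that every optimal graphon is an analytic latent position model of bounded dimension.
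\end{abstract}

\maketitle

\section{Theory}\label{theory}
Suppose that each vertex $x\in[n]=\{1,\ldots,n\}$ carries a vector of covariates $\zeta_x\in[0,1]^m$. Fix finite simple graphs $H_1,\ldots,H_s$ without isolated vertices. For each vertex $u$ of $H_i$, fix a polynomial $f_{i,u}$ with $|f_{i,u}|\le1$ on $[0,1]^m$. Given real parameters $\beta_1,\ldots,\beta_s$ and a symmetric $n\times n$ matrix $A$, put
\begin{equation}\label{tdef}
T(A):=\sum_{i=1}^s\frac{\beta_i}{n^{|V(H_i)|}}\sum_{\phi:V(H_i)\to[n]}\ \prod_{u\in V(H_i)}f_{i,u}(\zeta_{\phi(u)})\prod_{uu'\in E(H_i)}A_{\phi(u)\phi(u')}\,.
\end{equation}
Identify a simple graph $G$ on $[n]$ with its adjacency matrix. The {\it exponential random graph model} is the probability measure
\[
\nu(G):=\frac{e^{n^2T(G)}}{Z}\,,\qquad Z:=\sum_Ge^{n^2T(G)}\,.
\]
When all $f_{i,u}$ equal $1$, the function $T$ is a linear combination of homomorphism densities, and this is the model of \cite{bbs,cd13}. To fit or test such a model one has to evaluate $Z$ and to draw graphs from $\nu$.

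A common approach to both tasks is importance sampling from a simpler measure $\mu$. Chatterjee and Diaconis \cite{cd18} proved that about $\exp(D(\nu\|\mu))$ draws are necessary and sufficient for this, provided that $\log(d\nu/d\mu)$ is concentrated under $\nu$. They list exponential random graphs among the examples to which their theory applies. If $\mu$ is the same model at another parameter value, the divergence is typically of order $n^2$. On the logarithmic scale, the sample is then comparable to the set of all graphs. The other main problem that they name, finding a good $\mu$, is not treated in \cite{cd18}.

Our main result solves this problem for all of the above models, if a draw is allowed to branch while it is being built. We write $\nu(g)$ for the expected value of a function $g$ under $\nu$.

\begin{thm}\label{mainthm}
Fix the graphs $H_i$, the polynomials $f_{i,u}$ and a number $B$. There is a constant $C$ for which the following holds. For all $n\ge C$, all $\beta\in[-B,B]^s$ and all covariates, a deterministic computation of length at most $\exp((\log n)^C)$ produces a table with three properties.
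\begin{enumerate}
\item[\textup{(i)}] The table contains a number between $Z/C$ and $CZ$.
\item[\textup{(ii)}] Using the table, one can generate in expected time $n^C$ a random finite list of graphs $G_i$ with weights $w_i\ge0$, such that $I(g):=\sum_iw_ig(G_i)$ satisfies
\[
\biggl|\frac{\ee I(g)}{Z}-\nu(g)\biggr|\le e^{-n^2/C}\quad\text{for all }0\le g\le1\,,\qquad \ee\bigl(I(1)^2\bigr)\le Cn^2Z^2\,.
\]
\item[\textup{(iii)}] For any $\epsilon\in(0,1)$, using the table and expected time $(n/\epsilon)^C$, one can compute a number that lies in $[(1-\epsilon)Z,(1+\epsilon)Z]$ with probability at least $3/4$. In the same time one can generate a graph whose law is within $\epsilon$ of $\nu$ in total variation.
\end{enumerate}
\end{thm}

The theorem holds at critical points, on coexistence curves, and in the regions where the model does not resemble any Erd\H{o}s--R\'enyi graph. In those regions even the limit of $n^{-2}\log Z$ is usually unknown. To our knowledge, the earlier general results determine $\log Z$ only up to an error $n^{2-c}$ for a small $c>0$, and no general algorithm achieving (iii) in time $\exp(n^{o(1)})$ was known.

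The result has limitations. We do not know whether the table can be built in polynomial time. The constant $C$ grows very quickly with $B$, so the theorem is about the complexity of the problem and is not a practical recipe. Sparse models, whose parameters grow with $n$, are not covered.

The table is small for a structural reason, which is easiest to state in the limit. Suppose that there are no covariates. A graphon is a symmetric measurable function $p:[0,1]^2\to[0,1]$, and $T(p)$ is defined by replacing the averages in \eqref{tdef} with integrals. Let $h(t):=-t\log t-(1-t)\log(1-t)$. It was shown in \cite{cd13} that $n^{-2}\log Z$ tends to the maximum of
\begin{equation}\label{varprob}
T(p)+\frac12\iint h(p(x,z))\,dx\,dz\,,
\end{equation}
and that a graph drawn from $\nu$ is close to a maximizer with high probability. Our second theorem describes all maximizers.

\begin{thm}\label{structhm}
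There is an integer $q$, depending only on the $H_i$ and $B$, such that for $\beta\in[-B,B]^s$ every maximizer of \eqref{varprob} has the form
\[
p(x,z)=w(\ell_x,\ell_z)\quad\text{a.e.},\qquad \ell_x\in[q]\times[0,1]^q\,.
\]
Here $x\mapsto\ell_x$ is measurable and $w$ is real analytic in its continuous arguments.
\end{thm}

In particular, the rows of a maximizer form a set of finite dimension. This is false without the entropy term, since some graphons that are determined by finitely many subgraph densities have an infinite-dimensional set of rows \cite{gkk}.

\begin{ex}[Edges and triangles]
Let $H_1$ be an edge and $H_2$ a triangle. For $\beta_2>0$ there is a low temperature region in which every local Markov chain mixes exponentially slowly \cite{bbs}. For fixed $\beta_1$ and very negative $\beta_2$, the maximizers of \eqref{varprob} are not constant \cite{cd13}. Theorem \ref{mainthm} covers the whole $(\beta_1,\beta_2)$ plane.
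\end{ex}

\begin{ex}[Covariates]
With $m=1$, the degree statistic $\sum_{x,z}G_{xz}\zeta_x$ and the homophily statistic $\sum_{x,z}G_{xz}(\zeta_x-\zeta_z)^2$ are linear combinations of terms of the form \eqref{tdef}. They may be combined with any subgraph counts. The vertices are then no longer exchangeable, and the input consists of $n$ arbitrary numbers.
\end{ex}

The scheme is described in Sections \ref{scheme} and \ref{moments}. All proofs are in Section \ref{proofs}.

\vskip.15in
\noindent{\bf Review of the literature.}
Models with subgraph counts go back to Frank and Strauss \cite{fs}. The usual Monte Carlo method for maximum likelihood, due to Geyer and Thompson \cite{gt}, estimates ratios of normalizing constants by importance sampling.

The closest algorithmic results concern the ferromagnetic case, in which every graph other than the edge has a nonnegative coefficient. Bhamidi, Bresler and Sly \cite{bbs} proved that the Glauber dynamics mixes rapidly at high temperature and slowly at low temperature. Bresler, Nagaraj and Nichani \cite{bnn} obtained efficient sampling at low temperature, away from critical points, by starting the dynamics from a suitable Erd\H{o}s--R\'enyi graph. Both arguments use the fact that ferromagnetic models look like Erd\H{o}s--R\'enyi graphs. Importance sampling for rare triangle counts was studied in \cite{bhln}, again in a region without symmetry breaking. When the coefficients may grow with $n$, the problem is computationally hard \cite{bde}.

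For general signs, Chatterjee and Dembo \cite{cdembo} and Eldan \cite{eldan} gave polynomial rates in the variational formula of \cite{cd13}. Eldan and Gross \cite{eg} showed that the model is roughly a mixture of stochastic block models that nearly solve a fixed point equation. Kenyon, Radin, Ren and Sadun \cite{krrs} proved that the optimizers are step functions when the graphs involved are stars. Theorem \ref{structhm} gives a weaker conclusion for arbitrary graphs.

Several ingredients below are borrowed. Gaussian auxiliary variables are the Hubbard--Stratonovich device. Koehler, Lee and Risteski \cite{klr} combined it with a grid to sample Ising models whose interaction is a small matrix plus one of low rank. In our setting the corresponding rank is of order $n$, and the main point is to avoid a grid of exponential size. Regularity partitions built from sampled vertices appear in \cite{ls}. Grouping configurations by their low moments is used for sums of indicators in \cite{dp}. The integration by parts in the proof of Proposition \ref{localprop} is in the spirit of Chatterjee's form of Stein's method \cite{chatterjee}. Turning rough counts for partial solutions into accurate ones goes back to Sinclair and Jerrum \cite{sj}. We use the branching version of this idea \cite{av}; see \cite{golowich} for a recent analysis of particle methods with inexact value functions.

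\section{Choosing the sampling measure}\label{scheme}
From now on, all constants depend only on the $H_i$, the $f_{i,u}$ and $B$, and $n$ is large. We first round the covariates to multiples of $n^{-2}$. The symbols $\zeta$ and $T$ will refer to the rounded model, and $T_0$ to the original one, so that $n^2|T-T_0|\le C$. The symbols $\nu$ and $Z$ keep their original meaning.

A {\it kernel} is a bounded symmetric function on $\Omega^2$, where $\Omega$ is a probability space. A matrix is a kernel on $[n]$ with the uniform measure. We use the Schatten norm
\[
\|A\|:=\biggl(\int A(x,z)A(z,x')A(x',z')A(z',x)\biggr)^{1/4}.
\]
It lies between the operator norm of $A$ on $L^2(\Omega)$ and $(\int A^2)^{1/2}$.

Suppose that each $x\in\Omega$ has a covariate $\zeta_x$ and a {\it class} $a_x$ in a set $\ca$ of size $q$. We write $\int_b$ for the integral over class $b$. For a symmetric matrix $W\in[0,1]^{\ca\times\ca}$, let $W^a(x,z):=W(a_x,a_z)$. For a function $r:\Omega\to[0,1]$ and a covariate $\zeta$, let $T_\bullet(A;r,\zeta)$ be the sum, over $i$ and $u\in V(H_i)$, of $\beta_i$ times the integral for $H_i$ in which $u$ is not integrated, but is given the covariate $\zeta$ and the row $r$.

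The first lemma says that near a step function, $T$ has appreciable curvature only in directions that change the degrees into the classes.

\begin{lmm}\label{hesslmm}
There is a constant $C_0\ge1$, not depending on $q$ or on $\delta\in(0,1)$, with the following property. Suppose that each $f_{i,u}(\zeta_x)$ varies by at most $\delta$ on each class, that $0\le A\le1$, and that $\|A-W^a\|\le5\delta$. Then the second derivatives of $T$ in $A$ and of $T_\bullet$ in $r$ satisfy
\begin{align*}
T''[X,X]&\le C_0\delta^{1/4}\iint X^2+C_0q\sum_{b\in\ca}\int\Bigl(\int_bX(x,z)\,dz\Bigr)^2dx\,,\\
T_\bullet''[X,X]&\le C_0\delta^{1/4}\int X^2+C_0q\sum_{b\in\ca}\Bigl(\int_bX\Bigr)^2.
\end{align*}
\end{lmm}

We now fix the parameters, in this order. Choose $\delta$ with $C_0\delta^{1/4}\le1/4$ and $2/\delta$ an integer. Let $k:=\lceil512\delta^{-4}\rceil$. Divide $[0,1]^m$ into cubes on which each $f_{i,u}$ varies by at most $\delta$. Let $\ca$ be the set of pairs consisting of an element of $\{0,1\}^k$ and a cube. Finally let $q:=|\ca|$ and $K:=C_0q$.

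Given a graph $G$ and a tuple $v=(v_1,\ldots,v_k)$ of distinct vertices, the class $a_x$ of $x$ consists of the pattern $(G_{xv_1},\ldots,G_{xv_k})$ and the cube containing $\zeta_x$. Let $\cw$ be the finite set of matrices $W$ whose entries are multiples of $\delta/2$. Let $\theta(G)$ be the average, over $v$, of the number of $W\in\cw$ with $\|G-W^a\|\le\delta$.

A {\it root} is a quadruple $\tau=(v,W,a,j)$. Here $a$ is a class assignment that arises from $v$ and some graph, and $j=(j_{xb})_{x\in[n],\,b\in\ca}$ is an array of integers in $[-n,2n]$. A root determines the status of every pair that meets $v$. Revealing the other pairs one at a time, in a fixed order, gives a binary tree below each root. We use the letter $\tau$ for any node of these trees, and call a pair {\it free} if it has not been revealed at $\tau$. We write $A\in\tau$ if $A$ is a symmetric matrix with zero diagonal and entries in $[0,1]$ that agrees with the revealed pairs. The letter $G$ always denotes a graph.

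Let $d_{xb}(G)$ be the number of neighbors of $x$ in class $b$. For a given root, let $U$ be the multilinear polynomial in the variables $A_e$, indexed by pairs $e$, such that for all graphs
\[
U(G)=n^2T(G)-\frac Kn\sum_{x,b}\bigl(d_{xb}(G)-j_{xb}\bigr)^2.
\]
For a set $F$ of pairs, $\partial_F$ denotes the mixed derivative in the variables $A_e$, $e\in F$, and $v(F)$ is the number of vertices that $F$ covers. Put
\[
\kappa:=\sum_{j\in\mathbb Z}e^{-Kj^2/n},\qquad\kappa(d):=\sum_{j=-n}^{2n}e^{-K(d-j)^2/n},\qquad R:=\frac{n!\,\kappa^{nq}}{(n-k)!}\,,
\]
and define
\[
\omega(G):=1_{\{\|G-W^a\|\le\delta\}}\,\frac{e^{n^2(T_0(G)-T(G))}}{\theta(G)}\prod_{x,b}\frac{\kappa}{\kappa(d_{xb}(G))}\,,\qquad
Z(\tau):=\sum_{\substack{G\in\tau\\ \|G-W^a\|\le5\delta}}e^{U(G)}.
\]

\begin{prop}\label{decprop}
We have $0\le\omega\le C$, and for every function $g$,
\begin{equation}\label{identity}
\sum_{\textup{roots }\tau}\ \sum_{G\in\tau}e^{U(G)}\omega(G)g(G)=RZ\,\nu(g)\,,\qquad\sum_{\textup{roots }\tau}Z(\tau)\le CRZ\,.
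\end{equation}
For $A,A'\in\tau$ and nonempty $F$,
\begin{equation}\label{coef}
|\partial_FU(A)|\le Cn^{2-v(F)},\qquad|U(A)-U(A')|\le Cn^2\|A-A'\|+Cn\,.
\end{equation}
If $\|A-W^a\|\le5\delta$, then the Hessian of $U$ at $A$ has no eigenvalue above $1$.
\end{prop}

Let $\Psi(A):=U(A)+\sum_eh(A_e)$. Since $h''\le-4$, the Hessian of $\Psi$ in the free variables is at most $-3$ on the ball $\|A-W^a\|\le5\delta$. Let $p(\tau)$ be the maximizer of $\Psi$ over the convex set $\{A\in\tau:\|A-W^a\|\le4\delta\}$, when this set is nonempty, and put
\[
\varrho(\tau):=\|p(\tau)-W^a\|\,.
\]
Nodes at which $\varrho$ is large may be thrown away.

\begin{prop}\label{pruneprop}
If $\varrho(\tau)\ge2\delta$, then $\sum_{G\in\tau}e^{U(G)}\omega(G)\le e^{-cn^2}Z(\tau)$ for a constant $c>0$.
\end{prop}

At the remaining nodes, $Z(\tau)$ can be computed up to a constant factor. Let $\logit t:=\log(t/(1-t))$. Call $p\in\tau$ {\it stationary} if $\|p-W^a\|\le4\delta$ and
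\[
\logit p_e=\partial_eU(p)+O(1/n)\quad\text{for all free }e\,.
\]
If $\varrho(\tau)<4\delta$, then $p(\tau)$ is stationary, with no error term. Let $D$ be the diagonal matrix with entries $D_e:=p_e(1-p_e)$, and let $J$ be the Hessian of $U$ at $p$. Both are indexed by the free pairs. Define
\begin{equation}\label{vdef}
V(\tau,p):=\Psi(p)-\frac12\log\det(I-DJ)+\frac12\sum_F\bigl(\partial_FU(p)\bigr)^2\prod_{e\in F}D_e\,,
\end{equation}
where $F$ runs over the triangles of free pairs.

\begin{prop}\label{localprop}
If $p$ is stationary at $\tau$, then $\log Z(\tau)=V(\tau,p)+O(1)$.
\end{prop}

The first term in \eqref{vdef} is the mean-field approximation. The other two are typically of order $n$, so they cannot be omitted.

\section{Reduction to moments}\label{moments}
There are $\exp(\Theta(n\log n))$ roots, and we must choose one with probability roughly proportional to $Z(\tau)$. This is possible because, up to a constant factor, $Z(\tau)$ depends only on the low moments of the vertex {\it labels}
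\[
\ell_x:=(a_x,\zeta_x,y_x)\in\cl:=\ca\times[0,1]^m\times[-1,2]^{\ca},\qquad y_{xb}:=j_{xb}/n\,.
\]

Consider any probability space $\Omega$ whose points have labels in $\cl$, and a kernel $p$ on $\Omega$ with rows $p_x:=p(x,\cdot)$. For rows $r,r'$ and labels $\ell=(a,\zeta,y)$ and $\ell'=(a',\zeta',y')$, put
\[
\Gamma_p(r,\ell;r',\ell'):=T'(p;r,\zeta;r',\zeta')-2K\Bigl(\int_{a'}r-y_{a'}\Bigr)-2K\Bigl(\int_{a}r'-y'_{a}\Bigr).
\]
Here $T'$ is a sum over $i$ and over ordered pairs $(u,u')$ of adjacent vertices of $H_i$. The summand is $\beta_i$ times the integral for $H_i$ with the edge $uu'$ deleted, in which $u$ is given $(r,\zeta)$ and $u'$ is given $(r',\zeta')$. When $\Omega=[n]$,
\begin{equation}\label{gradient}
\partial_{xz}U(A)=\Gamma_A(A_x,\ell_x;A_z,\ell_z)+O(1/n)\,.
\end{equation}
If $w$ is a kernel on $\cl$ and $\lambda$ is a probability measure on $\cl$, write $\Gamma^{w,\lambda}(\ell,\ell')$ for $\Gamma_w(w(\ell,\cdot),\ell;w(\ell',\cdot),\ell')$, computed on the space $(\cl,\lambda)$.

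\begin{prop}\label{analprop}
Suppose that $p$ satisfies the hypotheses on $A$ in Lemma \ref{hesslmm}, and that for some $\epsilon\in[0,1]$,
\[
|\logit p(x,z)-\Gamma_p(p_x,\ell_x;p_z,\ell_z)|\le\epsilon\quad\text{a.e.}
\]
Let $\lambda$ be the law of $\ell_x$. There are constants $\sigma,C>0$ and a kernel $w$ on $\cl$ with the following properties.
\begin{enumerate}
\item[\textup{(a)}] In the continuous coordinates, $\logit w$ extends holomorphically to a complex $\sigma$-neighborhood of $\cl^2$. There its modulus is at most $C$ and its imaginary part lies in $[-1,1]$.
\item[\textup{(b)}] $|w(\ell_x,\ell_z)-p(x,z)|\le C\epsilon$ a.e.
\item[\textup{(c)}] $|\logit w(\ell,\ell')-\Gamma^{w,\lambda}(\ell,\ell')|\le C\epsilon$ for all $\ell,\ell'\in\cl$.
\end{enumerate}
\end{prop}

Divide $\cl$ into a bounded number of boxes, each contained in one class and with sides at most $\sigma/2$. Let $L:=\lceil(\log n)^3\rceil$. Say that two roots are in the same {\it cell} if
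\begin{itemize}
\item they have the same $v$, the same $W$, and the same labels at $v_1,\ldots,v_k$; and
\item for each box and each monomial of degree at most $L$ in $(\zeta,y)$, they give the same sum of the monomial over the other vertices with labels in that box.
\end{itemize}
The coordinates of all labels are multiples of $n^{-2}$. So each sum takes $n^{O(L)}$ values, and the number of cells is at most $\exp((\log n)^C)$.

\begin{prop}\label{cellprop}
Suppose that the roots $\tau$ and $\tau'$ are in the same cell, and that $\varrho(\tau)\le3.5\delta$. Then $\varrho(\tau')=\varrho(\tau)+o(1)$ and $\log Z(\tau')=\log Z(\tau)+O(1)$.
\end{prop}

We can now state the scheme. To {\it examine} a node $\tau$, compute $p(\tau)$ to accuracy $n^{-3}$. If the computed value of $\varrho(\tau)$ exceeds $3\delta$, discard $\tau$. Otherwise retain it, and let $V(\tau)$ be the value of \eqref{vdef} at the computed point.

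The table lists the nonempty cells and the number of roots in each. One representative root of each cell is examined, and the decision and the value of $V$ are assigned to every root of that cell. Let $Z^*$ be the sum of $e^{V(\tau)}$ over all retained roots. One draw is generated as follows.
\begin{enumerate}
\item[1.] Place one particle at a retained root $\tau$, chosen with probability $e^{V(\tau)}/Z^*$.
\item[2.] For each particle at a node $\tau$ that is not a leaf, examine the two children of $\tau$. At each retained child $\tau'$, place an independent Poisson number of particles with mean $e^{V(\tau')-V(\tau)}$. Repeat with the new particles.
\item[3.] For each particle at a leaf, output its graph $G$ with weight $Z^*\omega(G)/R$.
\end{enumerate}

\section{Proofs}\label{proofs}
We repeatedly use the counting lemma, in the following form. Consider an integral over the vertices of a fixed graph, in which the vertices and edges carry functions bounded by $1$. If the kernel $A$ on one edge is replaced by $A'$, the integral changes by at most $\|A-A'\|$. To see this, fix all variables except the two endpoints of that edge, and use the operator norm.

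\begin{proof}[Proof of Lemma \ref{hesslmm}]
Let $\Delta$ be a function bounded by $1$ on a product of two probability spaces. Suppose that $|\iint g\Delta g'|\le\eta$ for all one-variable functions $g,g'$ bounded by $1$. Then the four-cycle integral of $\Delta$ is at most $\eta$. Hence the operator norm of $\Delta$ is at most $\eta^{1/4}$.

The form $T_\bullet''[X,X]$ is a bounded linear combination of terms
\[
\iint X(z)X(z')M(z,z')\,dz\,dz'.
\]
Here $z$ and $z'$ stand for two neighbors of $u$, and $M$ is the integral over the rest of $H_i$. The row $r$ enters $M$ only as a weight on the other neighbors of $u$.

Replace each $f_{i,u'}(\zeta)$, $u'\ne u$, by one of its values on the same class. This changes $M$ by $O(\delta)$ uniformly. Next replace $A$ by $W^a$ on every edge that does not contain $u$. By the counting lemma and the first paragraph, this changes $M$ by $O(\delta^{1/4})$ in operator norm. The resulting function is bounded by $1$ and depends only on $(a_z,a_{z'})$. Its quadratic form is therefore at most $(\sum_b|\int_bX|)^2\le q\sum_b(\int_bX)^2$. This proves the second inequality.

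The form $T''[X,X]$ is a sum over pairs of distinct edges of $H_i$. If the two edges share a vertex, fix its value $x$, apply the preceding argument with $r=A_x$, and integrate over $x$.

If the edges are disjoint, the term has the form $\int X(x,z)X(x',z')M(x,z;x',z')$. Regard $M$ as an operator on $L^2(\Omega^2)$, and make the same replacements at all vertices and all remaining edges. The counting lemma still applies with test functions $g(x,z)$ and $g'(x',z')$, because neither depends on both endpoints of a remaining edge. So $M$ again changes by $O(\delta^{1/4})$ in operator norm. The new quadratic form is at most
\[
\Bigl(\sum_{b,b'}\Bigl|\int_{b'}\int_bX\Bigr|\Bigr)^2\le q\sum_b\int\Bigl(\int_bX(x,z)\,dz\Bigr)^2dx\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{decprop}]
We first show that $\theta(G)\ge1/2$. Choose $v$ at random. Let $\Pi$ be the orthogonal projection onto vectors that are constant on classes. Let $g_z$ be column $z$ of $G$, and put $S:=k^{-1}\sum_ig_{v_i}g_{v_i}^{T}$. Since $\Pi g_{v_i}=g_{v_i}$,
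\[
\|(I-\Pi)G\|^4=n^{-2}\bigl\|(I-\Pi)(n^{-1}GG^T-S)(I-\Pi)\bigr\|_{\mathrm{HS}}^2\le n^{-2}\bigl\|n^{-1}GG^T-S\bigr\|_{\mathrm{HS}}^2\,.
\]
Here the Schatten norm of a nonsymmetric matrix is defined through its singular values, and HS is the Hilbert--Schmidt norm. Each entry of $S$ is a sample mean with variance at most $1/k$, so the right side has mean at most $1/k$. Thus, with probability at least $1/2$,
\[
\|G-\Pi G\Pi\|\le2\|(I-\Pi)G\|\le\delta/2\,.
\]
Rounding the entries of $\Pi G\Pi$ then gives $W\in\cw$ with $\|G-W^a\|\le\delta$.

For integers $0\le d\le n$ we have $\kappa(d)/\kappa=1-O(e^{-n/2})$. Hence $\omega\le C$. Both statements in \eqref{identity} follow by fixing $G$, summing over $j$, and then summing over $v$ and $W$.

Write $U=\sum_Fc_F\prod_{e\in F}A_e$. By the definition of $U$, only sets $F$ with boundedly many vertices occur, and $c_F=O(n^{2-v(F)})$ for $F\ne\emptyset$. Summing over supersets of $F$ gives the first bound in \eqref{coef}.

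Let $\bar U(A)$ be the expression defining $U(G)$, with $A$ substituted for $G$ and with $d_{xb}(A):=\sum_{z:a_z=b}A_{xz}$. The difference $U-\bar U$ comes from non-injective maps $\phi$ and from the squares $A_e^2$ in the penalty. A monomial of $U-\bar U$ supported on $F$ has coefficient $O(n^{1-v(F)})$. So $U-\bar U$ is $O(n)$, its first derivatives are $O(1/n)$, and its Hessian has absolute row sums $O(1/n)$. This gives \eqref{gradient}.

The second bound in \eqref{coef} holds for $\bar U$, and hence for $U$. For $T$ it is the counting lemma, and for the penalty it follows from the operator norm. Finally, Lemma \ref{hesslmm} and the choice of $\delta$ and $K$ give
\[
\bar U''[X,X]\le\frac12\sum_eX_e^2+\frac{C_0q-2K}{n}\sum_{x,b}d_{xb}(X)^2\le\frac12\sum_eX_e^2\,.\qedhere
\]
\end{proof}

We need two more lemmas. The first is the usual mean-field estimate. For $t\in[0,1]$, let $U_t:=tU+(1-t)\sum_e\alpha_eA_e$, where the $\alpha_e$ are bounded. Let $\Psi_t:=U_t+\sum_eh(A_e)$.

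\begin{lmm}\label{ldlmm}
Fix $\eta>0$. If $\cs$ is a nonempty set of graphs in $\tau$, then
\[
\log\sum_{G\in\cs}e^{U_t(G)}\le\sup_A\Psi_t(A)+C\eta n^2+o(n^2)\,,
\]
where $A$ runs over the points of the convex hull of $\cs$ that are within $2\eta$ of $\cs$. Conversely, for any $A\in\tau$, the logarithm of the sum of $e^{U_t(G)}$ over $G\in\tau$ with $\|G-A\|\le\eta$ is at least $\Psi_t(A)-o(n^2)$.
\end{lmm}
\begin{proof}
A graph has at most $16\eta^{-4}$ eigenvalues of modulus greater than $\eta^2n/4$. The rest of its spectral decomposition has norm at most $\eta/2$. Rounding the large eigenvalues and their eigenvectors to a net, we can cover all graphs by $e^{O_\eta(n)}$ balls of radius $\eta$.

Consider the probability measure proportional to $e^{U_t}$ on the part of $\cs$ in one ball, and let $A$ be its mean. The logarithm of its normalizing constant equals its entropy plus the mean of $U_t$. The entropy is at most $\sum_eh(A_e)$. By \eqref{coef}, the mean of $U_t$ is at most $U_t(A)+C\eta n^2+Cn$. This proves the upper bound.

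For the lower bound, let $G$ have independent edges with probabilities $A_e$. Then $\ee\|G-A\|^4=O(1/n)$. By \eqref{coef} and Chebyshev's inequality, with probability $1-o(1)$ we have $U_t(G)=U_t(A)+o(n^2)$, and the outcome $G$ has probability $\exp(-\sum_eh(A_e)+o(n^2))$.
\end{proof}

For a vector $b$ indexed by pairs, put $|b|_x^2:=n^{-1}\sum_{e\ni x}b_e^2$ and $|b|_*^2:=n^{-2}\sum_eb_e^2$.

\begin{lmm}\label{reslmm}
Let $\Lambda$ and $J$ be symmetric matrices indexed by a set of pairs. Suppose that $\Lambda$ is diagonal with entries at least $4$, and that $J$ has zero diagonal and no eigenvalue above $1$. Suppose also that $|J_{ee'}|\le Cn^{2-v(\{e,e'\})}$. If $(\Lambda-J)X=b$, then for each $e=xz$,
\[
|X_e|\le C'\bigl(|b_e|+|b|_x+|b|_z+|b|_*\bigr)\,.
\]
In particular, $(\Lambda-J)^{-1}$ is bounded on $\ell^\infty$, uniformly in $n$.
\end{lmm}
\begin{proof}
Since $\Lambda-J\ge3$, we have $|X|_*\le|b|_*$. Now consider only the equations indexed by pairs containing $x$. The corresponding principal submatrix is again at least $3$. In the equation for $xz$, the pairs not containing $x$ contribute $O(|X|_z+|X|_*)$. The mean of $|X|_z^2$ over $z$ is $2|X|_*^2$. Hence $|X|_x=O(|b|_x+|b|_*)$. Finally, the equation for $e$ gives $4|X_e|\le|b_e|+O(|X|_x+|X|_z+|X|_*)$.
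\end{proof}

\begin{proof}[Proof of Proposition \ref{pruneprop}]
Let $\cs$ be the set of $G\in\tau$ with $\|G-W^a\|\le\delta$, and let $p=p(\tau)$. Every $A$ in the convex hull of $\cs$ has $\|A-p\|\ge\delta$. By strong concavity,
\[
\Psi(A)\le\Psi(p)-\frac32\sum_e(A_e-p_e)^2\le\Psi(p)-\frac34\delta^2n^2.
\]
Apply Lemma \ref{ldlmm} with $t=1$ and small $\eta$. Use the upper bound for $\cs$, and the lower bound at $p$ for $Z(\tau)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{localprop}]
By \eqref{coef}, $p_e$ is bounded away from $0$ and $1$ for free $e$. Put $X:=G-p$ and $X^F:=\prod_{e\in F}X_e$. Below, sums and sets of pairs involve only free pairs. Let
\[
\Phi:=U(G)-U(p)-\sum_eX_e\logit p_e=\sum_{F\ne\emptyset}c_FX^F.
\]
Then $c_F=\partial_FU(p)=O(n^{2-v(F)})$ for $|F|\ge2$. Stationarity gives $c_{\{e\}}=O(1/n)$.

Let $\mu$ be the law of independent edges with probabilities $p_e$. For $t\in[0,1]$, let $\pp_t$ be proportional to $e^{t\Phi}\mu$ on $\{G\in\tau:\|G-W^a\|\le5\delta\}$. This set has $\mu$-probability $1-o(1)$, and $e^{U(G)}=e^{\Psi(p)+\Phi}\mu(G)$. Therefore
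\begin{equation}\label{thermo}
\log Z(\tau)=\Psi(p)+\int_0^1\ee_t\Phi\,dt+o(1)\,.
\end{equation}
We compute $\ee_t\Phi$ with error $O(1)$, uniformly in $t$. The subscript on $\ee_t$ is dropped.

\medskip
\noindent{\it Step 1: the boundary can be ignored.}
The measure $\pp_t$ is proportional to $e^{U_t}$, with $\alpha_e=\logit p_e$. On the ball of radius $5\delta$, stationarity and concavity give
\begin{equation}\label{concave}
\Psi_t(A)\le\Psi_t(p)+O(n)-\tfrac34n^2\|A-p\|^2.
\end{equation}
By Lemma \ref{ldlmm}, $\pp_t(\|X\|>\delta/2)\le e^{-cn^2}$. If $\|X\|\le\delta/2$, changing boundedly many pairs cannot take $G$ out of the ball. So we may ignore the restriction to the ball when conditioning on all but boundedly many pairs. The resulting errors are exponentially small and are not displayed.

\medskip
\noindent{\it Step 2: the local fields are small.}
For free $e$, define $\pi_e$ by $\logit\pi_e=\partial_eU_t(G)$. This is the conditional probability of $e$ given the other pairs. Put $\pi_e:=G_e$ for revealed $e$, and let $\xi:=G-\pi$. Let
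\[
u_e:=\logit\pi_e-\logit p_e=t\sum_{F\not\ni e}c_{F\cup\{e\}}X^F.
\]
We claim that
\begin{equation}\label{fourth}
\ee(u_e^4)=O(n^{-2})\,.
\end{equation}

Let $\Delta_eg$ be the change in $g$ when $G_e$ goes from $0$ to $1$. Then $|\ee(\xi_eg)|\le\ee|\Delta_eg|$. Also $\Delta_e\pi_{e'}=O(1/n)$ for all $e'$, by \eqref{coef}. Fix a vertex $x$ and consider a sum
\[
S=\frac1n\sum_za_z\xi_{xz}\,,
\]
where $a_z$ is a bounded constant times a product of boundedly many entries of $G$ or $\pi$ at pairs not containing $x$. For free $e\ni x$, both $\Delta_eS$ and $\Delta_ea_z$ are $O(1/n)$. Hence
\[
\ee(S^4)=\frac1n\sum_z\ee(\xi_{xz}a_zS^3)\le\frac Cn\bigl(\ee(S^2)+n^{-2}\bigr)\,,
\]
and so $\ee(S^4)=O(n^{-2})$.

This has two consequences. First, $\|\xi\|^4$ is the average over $x,x'$ of $(n^{-1}\sum_z\xi_{xz}\xi_{x'z})^2$. For $x\ne x'$, the inner sum is a difference of two sums $S$. So $\ee\|\xi\|^8=O(n^{-2})$.

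Second, let $b_e:=\partial_eU_t(G)-\partial_eU_t(\pi)$. In each monomial of $\partial_eU_t$, replace $G$ by $\pi$ one pair at a time. Each resulting term has one factor $\xi_{xz}$, and we may take $z\notin e$. Sum first over $z$, keeping the other vertices fixed. This bounds $|b_e|$ by a combination of terms $|S|$ with bounded total weight. So $\ee(b_e^4)=O(n^{-2})$.

With probability $1-O(n^{-2})$, both $\|X\|$ and $\|\xi\|$ are at most $\delta/2$. Then $\pi$ lies in the ball of radius $5\delta$. Subtract the equations
\[
\logit\pi_e=\partial_eU_t(\pi)+b_e\,,\qquad\logit p_e=\partial_eU_t(p)+O(1/n)\,.
\]
This gives $(\Lambda-\bar J)(\pi-p)=b+O(1/n)$, where $\Lambda$ and $\bar J$ are the averages of $\logit'$ and of the Hessian of $U_t$ along the segment from $p$ to $\pi$. Lemma \ref{reslmm} and Minkowski's inequality now give $\ee(\pi_e-p_e)^4=O(n^{-2})$. Since $\pi_e$ and $p_e$ are bounded away from $0$ and $1$, \eqref{fourth} follows.

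\medskip
\noindent{\it Step 3: a first bound on joint moments.}
For sets $F$ of bounded size, let $M(F):=\ee(X^F)$. Given the pairs outside $F$, the law of the pairs in $F$ is $\mu$ tilted by $\exp(\sum_{\emptyset\ne Q\subseteq F}\gamma_QX^Q)$. Here $\gamma_{\{e\}}=u_e+O(1/n)$, and $\gamma_Q=O(n^{2-v(Q)})$ for $|Q|\ge2$.

The conditional mean of $X^F$ is a smooth function of the $\gamma_Q$. It vanishes if, for some $e\in F$, all $\gamma_Q$ with $e\in Q$ vanish. Expanding it in mixed differences at the origin, we see that it is at most a constant times
\[
\sum_{\mathcal C}\prod_{Q\in\mathcal C}|\gamma_Q|\,,
\]
where $\mathcal C$ runs over the covers of $F$. By \eqref{fourth} and H\"older's inequality, each of up to four singletons in a cover contributes a factor $n^{-1/2}$ to the expectation. A two-edge path or a triangle contributes $n^{-1}$, and any other set contributes $n^{-2}$. Therefore $M(F)=O(1/n)$ for $|F|\ge2$. Moreover,
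\begin{equation}\label{large}
M(F)=O(n^{-2})\ \text{ if $|F|\ge4$, unless $F$ is a triangle and one more edge.}
\end{equation}

Next, $M(\{e\})=\ee(\pi_e-p_e)=D_e\ee(u_e)+O(1/n)$. Expanding $u_e$ gives
\[
D_e^{-1}M(\{e\})-t\sum_{e'}J_{ee'}M(\{e'\})=O(1/n)\,.
\]
By Lemma \ref{reslmm}, we conclude that
\begin{equation}\label{small}
M(F)=O(1/n)\quad\text{for every nonempty }F\,.
\end{equation}

\medskip
\noindent{\it Step 4: the moments to order $n^{-2}$.}
Fix a nonempty $F$ and $e\notin F$. By Taylor's formula and \eqref{fourth}, there are bounded constants $\alpha,\alpha'$ such that
\[
D_e^{-1}M(F\cup\{e\})=D_e^{-1}\ee\bigl(X^F(\pi_e-p_e)\bigr)=\ee\bigl(X^F(u_e+\alpha u_e^2+\alpha'u_e^3)\bigr)+O(n^{-2})\,.
\]
Expand the powers of $u_e$. A term is indexed by sets $Q_1,\ldots,Q_l$ not containing $e$, with $l\le3$. Its coefficient is $O(\prod_in^{-\max(v_i,1)})$, where $v_i$ is the number of vertices of $Q_i$ outside $e$.

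Call the term {\it generic} if the $Q_i$ are nonempty, and their vertex sets outside $e$ are disjoint from each other and from the vertices of $F$. The absolute coefficients of the generic terms have sum $O(1)$. Those of the other terms have sum $O(1/n)$.

In a non-generic term, remove repeated factors using $X_{e'}^2=(1-2p_{e'})X_{e'}+D_{e'}$. By \eqref{small}, the nonconstant monomials that result contribute $O(n^{-2})$ in total. A constant arises only if every pair in the term is repeated. Among such terms, the total coefficient of those with a given pattern of coincidences is $O(n^{-d})$, where
\begin{itemize}
\item each empty $Q_i$ adds $1$ to $d$;
\item each vertex outside $e$ and $F$ lies in at least two of the $Q_i$, and so adds at least $1$;
\item each vertex of $F$ outside $e$ adds the number of $Q_i$ containing it, which is at least $1$.
\end{itemize}
There is at least one vertex of the last kind, and every nonempty $Q_i$ has a vertex outside $e$. So $d\ge2$ unless $l=1$ and $Q_1=F$. Consequently
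\begin{equation}\label{sd}
D_e^{-1}M(F\cup\{e\})-t\sum_{e'\notin F}J_{ee'}M(F\cup\{e'\})=t\,c_{F\cup\{e\}}\prod_{e'\in F}D_{e'}+E+O(n^{-2})\,.
\end{equation}
Here $E$ is a combination, with bounded total weight, of moments $M(F\cup Q)$ from generic terms with $|Q|\ge2$.

Every pair in such a $Q$ contains a vertex outside $e$ and $F$. If $|Q|=2$, then no triangle of $F\cup Q$ uses a pair of $Q$, because its third side would have to be $e$. We now apply \eqref{sd} in three cases.

\smallskip
(a) Let $F$ be a triangle. Then $E=O(n^{-2})$ by \eqref{large}, and $c_{F\cup\{e\}}=O(n^{-2})$. Lemma \ref{reslmm} gives $M(F\cup\{e\})=O(n^{-2})$. This removes the exception in \eqref{large}.

\smallskip
(b) Let $|F|=2$. Again $E=O(n^{-2})$. The right side of \eqref{sd} is $O(n^{-2})$, except for at most one $e$ that completes a triangle, where it is $O(1/n)$. For any vector $b$,
\begin{equation}\label{resolvent}
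(D^{-1}-tJ)^{-1}b=Db+(D^{-1}-tJ)^{-1}tJDb\,.
\end{equation}
For our right side, $JDb=O(n^{-2})$ in $\ell^\infty$. By Lemma \ref{reslmm}, every set $F'$ of three pairs therefore satisfies
\[
M(F')=t\,c_{F'}\prod_{e\in F'}D_e+O(n^{-2})\,.
\]
In particular, $M(F')=O(n^{-2})$ unless $F'$ is a triangle.

\smallskip
(c) Let $F=\{e_0\}$. By (a) and (b), $E=O(n^{-2})$. Put $m_e:=M(\{e_0,e\})$ for $e\ne e_0$, and $m_{e_0}:=D_{e_0}$. Then \eqref{sd} says that $(D^{-1}-tJ)m$ is $O(n^{-2})$ at each $e\ne e_0$. At $e_0$ it is $1+O(1/n)$, by \eqref{small}. By \eqref{resolvent}, the off-diagonal entries of $(D^{-1}-tJ)^{-1}$ are $O(1/n)$. Hence
\[
M(\{e_0,e\})=\bigl((D^{-1}-tJ)^{-1}\bigr)_{ee_0}+O(n^{-2})\,.
\]

\medskip
\noindent{\it Step 5: conclusion.}
We have $\sum_{|F|\ge2}|c_F|=O(n^2)$, and $\sum_e|c_{\{e\}}M(\{e\})|=O(1)$. So Step 4 gives
\[
\ee\Phi=\frac12\tr\bigl(J(D^{-1}-tJ)^{-1}\bigr)+t\sum_{\text{triangles }F}c_F^2\prod_{e\in F}D_e+O(1)\,.
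\]
Substituting this in \eqref{thermo} and integrating gives \eqref{vdef}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{analprop}]
Keep $p$ fixed. For a label $\ell=(a,\zeta,y)$, consider the following equation for an unknown row $r$:
\begin{equation}\label{roweq}
\logit r(z)=\Gamma_p(r,\ell;p_z,\ell_z)\quad\text{for a.e. }z\,.
\end{equation}
As a function of $r$, the right side is the $L^2(\Omega)$ gradient of
\[
T_\bullet(p;r,\zeta)-K\sum_b\Bigl(\int_br-y_b\Bigr)^2
\]
plus a linear functional. Let $M_r$ be its derivative in $r$. This is an integral operator with a bounded kernel. By Lemma \ref{hesslmm}, $M_r\le1$ for all $r:\Omega\to[0,1]$.

After adding $\int h(r)$, the functional is therefore strongly concave and continuous on a closed bounded convex subset of $L^2$. Its maximizer $r(\ell)$ is the unique solution of \eqref{roweq}. Since $\Gamma_p$ is bounded, $r(\ell)$ is bounded away from $0$ and $1$.

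Let $\Lambda\ge4$ be a multiplication operator and $M$ an average of operators $M_r$. If $(\Lambda-M)X=b$, then $3\|X\|_2\le\|b\|_2$ and $4\|X\|_\infty\le\|b\|_\infty+C\|X\|_2$. So the linearization of \eqref{roweq} has a uniformly bounded inverse on $L^\infty$.

Both sides of \eqref{roweq} are holomorphic and bounded in $(r,\zeta,y)$ on a complex ball of fixed radius around $(r(\ell),\ell)$, with the $L^\infty$ norm on $r$. By the holomorphic implicit function theorem, $r(\ell)$ extends holomorphically to a polydisc of fixed radius around each real label. At real labels, the extension is real and equals $r(\ell)$, by uniqueness. So these local extensions agree with one another. Define $w$ by
\[
\logit w(\ell,\ell'):=\Gamma_p(r(\ell),\ell;r(\ell'),\ell')\,.
\]
This function is symmetric, and (a) holds if $\sigma$ is small enough.

By hypothesis, the row $p_x$ solves \eqref{roweq} for $\ell=\ell_x$, with error at most $\epsilon$. Subtracting the two equations and using the bound on the inverse gives $\|r(\ell_x)-p_x\|_\infty\le C\epsilon$ for a.e.\ $x$. Comparing the definition of $w$ with \eqref{roweq}, we get
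\[
w(\ell,\ell_z)=r(\ell)(z)+O(\epsilon)\,.
\]
Taking $\ell=\ell_x$ proves (b). Finally, in the definition of $w$, replace $p(x,z)$ by $w(\ell_x,\ell_z)$, and replace the rows $r(\ell)$ and $r(\ell')$ by the corresponding rows of $w$. The error is $O(\epsilon)$, and the result is $\Gamma^{w,\lambda}(\ell,\ell')$. This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{cellprop}]
Let $\Omega$ be the set of vertices outside $v$, with the uniform measure. Let $\lambda$ and $\lambda'$ be the empirical laws of the labels on $\Omega$, for $\tau$ and $\tau'$.

Suppose that $g$ is a function on $\cl^l$ that is holomorphic and bounded by $M$ on the $\sigma$-neighborhood. In any one variable, and on any box, its Taylor polynomial of degree $L$ at the center has error $O(M2^{-L})$. That polynomial has the same integral over the box under $\lambda$ and $\lambda'$. Changing one variable at a time, we get
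\begin{equation}\label{match}
\Bigl|\int g\,d\lambda^{\otimes l}-\int g\,d\lambda'^{\otimes l}\Bigr|\le ClM2^{-L}.
\end{equation}

Restrict $p(\tau)$ to $\Omega$. Deleting $k$ vertices and altering the diagonal changes $\Gamma$ by $O(1/n)$ and the norm by $o(1)$. Choose the diagonal entries by $\logit p(x,x)=\partial$-formula \eqref{gradient}, that is, as $\Gamma_{p(\tau)}(p_x,\ell_x;p_x,\ell_x)$. Then Proposition \ref{analprop} applies with $\epsilon=O(1/n)$, and gives a kernel $w$.

Define $p\in\tau$ and $p'\in\tau'$ by evaluating this same $w$ at the labels of $\tau$ and $\tau'$, on all free pairs. By (a) and \eqref{match}, $\Gamma^{w,\lambda'}=\Gamma^{w,\lambda}+O(1/n)$. By (b) and \eqref{match}, the distances of $p$ and $p'$ from their step matrices are both $\varrho(\tau)+o(1)$. So (c) and \eqref{gradient} show that $p$ is stationary at $\tau$, and that $p'$ is stationary at $\tau'$.

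Since $\Psi(p(\tau'))\ge\Psi(p')$, inequality \eqref{concave} with $t=1$ gives $\|p(\tau')-p'\|=o(1)$. This proves the first assertion.

By Proposition \ref{localprop}, it remains to show that $V(\tau,p)=V(\tau',p')+O(1)$. The eigenvalues of $DJ$ lie in $[-C,1/4]$. Expanding $\log(1-x)$ about $x=-C$, we can approximate it on this interval, with error $n^{-2}$, by a polynomial of degree $O(\log n)$ with coefficients $n^{O(1)}$. So, with error $O(1)$, the log-determinant is a linear combination of the traces $\tr(DJ)^i$ with $i=O(\log n)$.

Now write out these traces, the value $\Psi(p)$, and the sum over triangles, as sums over tuples of vertices. Split each sum according to which vertices coincide and which belong to $v$. Then remove the restrictions of distinctness by inclusion--exclusion. Each summand is a polynomial in the continuous coordinates of the labels and in values of $w$ and $h(w)$, with coefficients that depend on the classes and on the data common to the cell.

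In this way $V(\tau,p)$ becomes, up to $O(1)$, a sum of $n^{O(\log n)}$ integrals $\int g\,d\lambda^{\otimes l}$ with $l=O(\log n)$. By (a), each $g$ is holomorphic and bounded by $n^{O(\log n)}$ on the $\sigma$-neighborhood. The expression for $V(\tau',p')$ is the same, with $\lambda'$ in place of $\lambda$. By \eqref{match}, the two expressions differ by at most $n^{O(\log n)}2^{-L}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We begin with the cost. Examining a node means maximizing a strongly concave function over an explicit convex set in $O(n^2)$ variables. A point that satisfies the norm constraint with room to spare is available. At a root, take $W^a$ with the revealed pairs and the diagonal corrected. At a child of a retained node, take the parent's maximizer with one entry changed. So the ellipsoid method finds $p(\tau)$ to the required accuracy in polynomial time. The values \eqref{vdef} and $\omega(G)$ are also computable in polynomial time. All other real arithmetic can be done to $n^3$ binary digits, and we ignore the rounding errors.

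To build the table, fix $v$, $W$ and the labels on $v$, in polynomially many ways. Add the other vertices one at a time. At each stage, record the number of label sequences that produce each vector of partial monomial sums. Each vertex has polynomially many possible labels, and there are at most $\exp((\log n)^C)$ vectors. This gives the size of each cell and a representative. Running the recursion backwards gives a uniformly random root of a given cell, in polynomial time. So step 1 of the scheme can be done in polynomial time, by first choosing a cell with a binary search.

By Propositions \ref{localprop} and \ref{cellprop}, every retained node satisfies
\begin{equation}\label{value}
C^{-1}Z(\tau)\le e^{V(\tau)}\le CZ(\tau)\,.
\end{equation}
At a leaf, $V=U(G)$ exactly. Every discarded node has $\varrho\ge2\delta$. For a root this follows from Proposition \ref{cellprop}: if it had $\varrho<2\delta$, its representative would have been retained.

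No discarded node that the scheme can reach lies below another. By Proposition \ref{pruneprop} and \eqref{identity}, the total of $e^{U}\omega$ below all discarded nodes is at most $Ce^{-cn^2}RZ$. Together with \eqref{identity} and \eqref{value}, this shows that $Z^*/R$ is within a constant factor of $Z$. This is (i).

Let $N(\tau)$ be the expected number of particles at $\tau$. If $\tau$ and its ancestors are retained, the Poisson means telescope, and $N(\tau)=e^{V(\tau)}/Z^*$. Otherwise $N(\tau)=0$. By \eqref{value}, the sum of $N(\tau)$ over any one level is bounded. Hence a draw takes polynomial expected time. Also, $\ee I(g)$ is $R^{-1}$ times the sum of $e^{U}\omega g$ over the leaves that can be reached. So \eqref{identity} gives the first bound in (ii).

Let $Y_\tau$ be the number of leaf particles descended from one particle at $\tau$. Then $\ee Y_\tau\le Z(\tau)e^{-V(\tau)}\le C$. If $\tau$ is not a leaf, then $Y_\tau$ is compound Poisson, and
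\[
\ee(Y_\tau^2)=(\ee Y_\tau)^2+\sum_{\tau'}e^{V(\tau')-V(\tau)}\,\ee(Y_{\tau'}^2)\,,
\]
where the sum is over the retained children. Iterating this, the total number $Y$ of leaf particles satisfies
\[
\ee(Y^2)=\sum_\tau N(\tau)(\ee Y_\tau)^2\le Cn^2,
\]
because there are fewer than $n^2$ levels. Since $I(1)\le CZY$, this completes (ii).

For (iii), suppose first that $\epsilon\ge e^{-c'n^2}$ for a small constant $c'$. Let $\bar I$ be the average of $\lceil C'n^2/\epsilon^2\rceil$ independent copies of $I$, with $C'$ large. By (ii),
\[
\ee|\bar I(1)/Z-1|\le\epsilon/4\,.
\]
By Markov's inequality, $\bar I(1)$ is the required estimate.

To generate a graph, choose one from the pooled list with probability proportional to its weight. If the total weight is zero, output any graph. For $0\le g\le1$, the conditional mean of $g$ at the chosen graph differs from $\bar I(g)/Z$ by at most $|\bar I(1)/Z-1|$. Taking expectations and using (ii) bounds the total variation distance by $\epsilon$.

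If $\epsilon<e^{-c'n^2}$, then listing all graphs takes time polynomial in $1/\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structhm}]
Let $p$ be a maximizer, and take $\Omega=[0,1]$. By the Euler--Lagrange equation for \eqref{varprob}, given in \cite[Section 6]{cd13}, $p$ is bounded away from $0$ and $1$ and
\[
\logit p(x,z)=T'(p;p_x;p_z)\quad\text{a.e.}
\]
The weak regularity lemma \cite{fk} says that every graphon is within $\eta$, in the cut norm, of a step function with at most $q(\eta)$ classes. By the first paragraph of the proof of Lemma \ref{hesslmm}, we can therefore find classes $a_x\in[q]$ and a matrix $W$ with $\|p-W^a\|\le\delta$, where $q$ depends only on $\delta$.

The proof of Proposition \ref{analprop} is valid for any set of $q$ classes, with $K=C_0q$. Put $y_{xb}:=\int_bp_x\in[0,1]$. The terms containing $K$ in $\Gamma_p(p_x,\ell_x;p_z,\ell_z)$ then vanish. So the proposition applies with $\epsilon=0$, and its parts (a) and (b) give the theorem.
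\end{proof}

\end{document}
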